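# Gizatullin's conjecture on the complement of a smooth cubic surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every automorphism of the complement of a smooth cubic surface in $\mathbb P^3$ is linear, as conjectured by Gizatullin. We also prove that every isomorphism between affine cubic threefolds with smooth surfaces at infinity is affine-linear, and the analogous statement for quartic double solids. These results follow from a classification of the boundary divisors of all log Fano completions of these threefolds.

## 1. Introduction

We work over $\mathbb C$.

### The problem and previous results

Gizatullin [Gi, p. 6] conjectured that $\operatorname{Aut}(\mathbb P^3\setminus S)=\operatorname{Aut}(\mathbb P^3,S)$ for every smooth cubic surface $S$; see also [Pu, §2]. A stronger conjecture [CDP, Conjecture 1.1] states that $\operatorname{Aut}(Y\setminus S)=\operatorname{Aut}(Y,S)$ for every smooth hyperplane section $S$ of a smooth cubic threefold $Y$. Dubouloz made a similar conjecture for quartic double solids (see [Pu, §2]). The difficulty is that $S$ is rational, so a birational map could contract it.

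To my knowledge, the best previous results are the following.

* Cheltsov, Dubouloz and Park [CDP, §2] proved Gizatullin's statement over a non-closed field when $S$ has no rational point. Over $\mathbb C$, they showed that $\mathbb P^3\setminus S$ contains no cylinder, and they settled the analogue for del Pezzo surfaces of degree 1 using work of Grinenko [CDP, §§1, 4].
* The statement is false for every singular irreducible cubic surface [CDP, BPvS].
* Blanc, Poloni and van Santen [BPvS, Theorem C and §2] proved that an open subset of $\mathbb P^3$ isomorphic to $\mathbb P^3\setminus S$ is again the complement of a smooth cubic surface. They describe the extension problem as wide open for every smooth cubic surface.
* Wang [Wa] recently showed that a smooth projective compactification of the complement of a smooth hypersurface in $\mathbb P^n$, with smooth connected boundary, is isomorphic to $\mathbb P^n$. This does not determine the pair or the automorphisms.

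### New results

Let $(\mathbf d;e)$ be one of
$$(1,1,1,1;\,3),\qquad (1,1,1,2;\,4),\qquad (1,1,2,3;\,6).$$
Let $S=\{F=0\}\subset\mathbb P(\mathbf d)$ be a smooth del Pezzo surface of degree $3$, $2$ or $1$ respectively, in its anticanonical model. Thus $F$ has weighted degree $e$. Let
$$f=F+(\text{arbitrary terms of lower weighted degree}),\qquad V=\{f=0\}\subset\mathbb A^4,$$
and let $Y=V\sqcup S$ be the closure of $V$ in $\mathbb P(1,\mathbf d)$. Then $Y$ is smooth along $S$, so $V$ has isolated singularities and is normal. We do not assume that $V$ is smooth. Primed letters denote a second set of such data.

**Theorem A.** *Every isomorphism $V\to V'$ extends to an isomorphism $Y\to Y'$. In particular, every isomorphism between affine cubic threefolds with smooth surfaces at infinity is the restriction of an affine-linear automorphism of $\mathbb A^4$.*

**Theorem B.** *Every isomorphism $\mathbb P(\mathbf d)\setminus S\to\mathbb P(\mathbf d)\setminus S'$ extends to an automorphism of $\mathbb P(\mathbf d)$. If $S$ is a smooth cubic surface, then every open embedding $\mathbb P^3\setminus S\hookrightarrow\mathbb P^3$ is the restriction of a linear automorphism.*

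This proves Gizatullin's conjecture, Conjecture 1.1 of [CDP], and Dubouloz's conjecture for smooth boundary. By the Lefschetz principle, both theorems hold over any field of characteristic zero.

A *Fano completion* of $V$ is a normal projective variety $X\supset V$ such that $\Sigma=X\setminus V$ is a prime divisor, $-(K_X+\Sigma)$ is $\mathbb Q$-Cartier and ample, and $(X,\Sigma)$ is purely log terminal (plt) near $\Sigma$. For example, $(Y,S)$ is one.

Call $P\in S$ *special* if $(S,T)$ is not log canonical (lc) at $P$ for some $T\in|-K_S|$. In §4 we attach an explicit valuation $v_{P,t}$ to each special point $P$ and each rational $t>0$.

**Theorem C.** *If $(X,\Sigma)$ is a Fano completion of $V$, then $\operatorname{ord}_\Sigma$ is either $\operatorname{ord}_S$ or one of the $v_{P,t}$. All of these valuations occur.*

### Method

Our method has a parallel in Blanc's work on complements of plane curves [Bl, Lemma 2.2 and Proposition 4.1]. He regards an isomorphism of complements as two completions of one affine surface. Each boundary is the last exceptional divisor of a tower of blow-ups over the other completion, and a singular curve dictates the tower.

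A similar picture appears here, one dimension higher. Our boundary $S$ is smooth, and the singular curve is an anticanonical curve $T$ inside it. A second Fano completion singles out such a curve (Lemma 3). The tower resolving $T$ determines a ray of completions of $V$, indexed by $t$. We compare the unknown completion with every member of the ray. Convexity in $t$ produces one value at which the two must have the same boundary valuation.

The comparison uses the log Noether–Fano method of [CDP], in a weighted form. The singular anticanonical curves also appear in the pencils studied in [DK]. The main new steps are the variation of $t$ and Proposition 4.

## 2. Tools

A divisorial valuation is $\nu=\lambda\operatorname{ord}_E$ with $\lambda\in\mathbb Q_{>0}$. For a nonzero rational form $\eta$ of top degree, put
$$A_\eta(\nu)=\lambda(\operatorname{ord}_E\eta+1).$$
Suppose that $\eta$ generates the canonical sheaf of a normal variety $Z$ and that $\nu$ has a centre on $Z$. Then the log discrepancy of $(Z,c\operatorname{div}g)$ at $\nu$ is $A_\eta(\nu)-c\,\nu(g)$. By the ramification formula, $A_\eta(\nu)$ does not change when $\nu$ is extended to a finite field extension; compare [KM, 5.20]. We allow negative coefficients when speaking of lc pairs.

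We use three published results.

**Inversion of adjunction** [Ka]. *Let $C$ be a normal Cartier divisor in a normal Gorenstein variety $Z$. Let $B$ be an effective $\mathbb Q$-Cartier divisor not containing $C$. Then $(Z,C+B)$ is lc at a point of $C$ if and only if $(C,B|_C)$ is.*

**Connectedness** (Kollár–Shokurov, [KM, 5.48]). *If $Z$ is smooth and projective, $B\ge0$, and $-(K_Z+B)$ is ample, then the non-klt locus of $(Z,B)$ is connected.*

**Theorem CPW** [CPW, Theorem 1.12]. *Let $S$ be a smooth del Pezzo surface of degree at most $3$. Let $D\sim_{\mathbb Q}-K_S$ be effective, with $(S,D)$ not lc at $P$. Then there is a unique $T\in|-K_S|$ such that $(S,T)$ is not lc at $P$, and $\operatorname{Supp}D$ contains every component of $T$.*

## 3. Weighted degrees

Let $R=\mathcal O(V)$, let $\Omega=\operatorname{Res}(dx_1\wedge\dots\wedge dx_4/f)$, and write $A=A_\Omega$. The form $\Omega$ generates $\omega_V$. A divisorial valuation of $\mathbb C(V)$ is *at infinity* if it has no centre on $V$.

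Let $a=(a_1,\dots,a_4)$ be positive integers with greatest common divisor $1$. Let $f_a$ be the part of $f$ of highest $a$-weight. Call $a$ *admissible* if $f_a$ is irreducible and not proportional to a coordinate, the cone $C_a=\{f_a=0\}$ is normal, and
$$k:=\textstyle\sum a_i-\deg_af>0.$$

For $g\in R$, let $\deg_a g$ be the least weighted degree of a polynomial representing $g$. The associated graded ring is the domain $\mathcal O(C_a)$, and we write $\bar g\in\mathcal O(C_a)$ for the leading form of $g$. Hence $v_a=-\deg_a$ is a valuation. It is divisorial, because its value group is $\mathbb Z$ and its residue field has transcendence degree $2$. For $a=\mathbf d$ we have $v_a=\operatorname{ord}_S$ and $k=1$.

For nonconstant $g\in R$, put
$$D_a(g)=\frac{k}{\deg_ag}\operatorname{div}\bar g\qquad\text{on }C_a.$$

**Lemma 1.** *Let $a$ be admissible.*

1. *We have $A(v_a)=-k$.*
2. *Let $\nu$ be at infinity, and put $s=\max_i(-\nu(x_i)/a_i)>0$. There is a point $o\in C_a\setminus\{0\}$, depending only on $\nu$ and $a$, with two properties.*
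   * *Its $i$-th coordinate vanishes whenever $-\nu(x_i)/a_i<s$.*
   * *If $g\in R$ is nonconstant and $A(\nu)-\frac{k}{\deg_ag}\,\nu(g)<0$, then $(C_a,D_a(g))$ is not lc at $o$.*

*Proof.* Put $X_i=\tau^{a_i}x_i$ and $\tilde f(X,\tau)=\tau^{\deg_af}f$. Let $\mathcal V=\{\tilde f=0\}\subset\mathbb A^5$. The divisor $\{\tau=0\}$ is $C_a$, and its complement is $V\times\mathbb G_m$. So $\mathcal V$ is normal. Its canonical sheaf is generated by
$$\operatorname{Res}\frac{dX_1\wedge\dots\wedge dX_4\wedge d\tau}{\tilde f}=\pm\,\tau^{k+1}\,\Omega\wedge\frac{d\tau}{\tau}.$$

Extend $\nu$ to $\mathbb C(V)(\tau)$ by
$$\mu\Big(\sum g_n\tau^n\Big)=\min_n\,(\nu(g_n)+ns).$$
This is a monomial valuation, with rational weights, in $\tau$ and a local equation of the divisor defining $\nu$. Hence it is divisorial, and $A_{\Omega\wedge d\tau/\tau}(\mu)=A(\nu)$.

We have $\mu(\tau)>0$ and $\mu(X_i)=a_is+\nu(x_i)\ge0$, with equality for some $i$. So the centre of $\mu$ lies in $C_a$ and is not the origin. Let $o$ be a nonzero point of this centre. It has the first property.

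The log discrepancy of $(\mathcal V,C_a)$ at $\mu$ is $A(\nu)+ks$. If $\nu=v_a$, then $s=1$ and $\mu=\operatorname{ord}_{C_a}$, whose log discrepancy is $0$. This proves (1).

Now let $M=\deg_ag$ and $c=k/M$. The function $\tau^Mg$ is regular on $\mathcal V$ and restricts to $\bar g$ on $C_a$. The log discrepancy of $(\mathcal V,\,C_a+c\operatorname{div}(\tau^Mg))$ at $\mu$ is
$$A(\nu)+ks-c\,(Ms+\nu(g))=A(\nu)-c\,\nu(g).$$
If this is negative, the pair is not lc at $o$, and inversion of adjunction gives (2). ∎

Let $(X,\Sigma)$ be a Fano completion of $V$, and put $r=-A(\operatorname{ord}_\Sigma)$. Taking $K_X=\operatorname{div}\Omega$ gives $K_X+\Sigma=-r\Sigma$. Hence $r>0$ and $\Sigma$ is $\mathbb Q$-Cartier and ample. Choose $N$ such that $N\Sigma$ is very ample, and set $L=H^0(X,N\Sigma)\subset R$.

**Lemma 2.** *Let $a$ be admissible with $v_a\ne\operatorname{ord}_\Sigma$. Let $o$ be the point given by Lemma 1 for $\nu=\operatorname{ord}_\Sigma$. For every $g\in L$ outside a proper linear subspace, $(C_a,D_a(g))$ is not lc at $o$.*

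*Proof.* The valuation $v_a$ is exceptional over $X$ and centred in $\Sigma$. Since $L$ has no base points, $\deg_ag=Nv_a(\Sigma)$ for $g$ outside a proper subspace. The plt condition gives
$$0<A(v_a)+r\,v_a(\Sigma)=-k+\frac rN\deg_ag.$$
As $\nu(g)\ge-N$, we obtain
$$A(\nu)-\frac{k}{\deg_ag}\,\nu(g)\le-r+\frac{kN}{\deg_ag}<0.$$
Now apply Lemma 1. ∎

## 4. The tower and the ray at a special point

### Normal forms

Let $P$ be special, and let $T\in|-K_S|$ be the curve that is not lc at $P$. According to the degree of $S$, it is a reduced plane cubic, a double cover of a line given by a nonzero binary quartic, or a Weierstrass cubic. Its singularity at $P$ is worse than a node.

We may therefore fix weighted homogeneous coordinates $x,y,z,w$ in which $P=(0:0:0:1)$, the curve $T$ is cut out by $x=0$, and
$$F=T(y,z,w)+xH(x,y,z,w),$$
with $T(y,z,w)$ as in the table. Since $S$ is smooth at $P$, the monomial $w^{e-1}$ occurs in $H$. We scale $x$ so that its coefficient is $1$.

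| $K_S^2$ | weights of $x,y,z,w$ | $T(y,z,w)$ | singularity | $(\alpha,\beta,\gamma)$ | type |
|---|---|---|---|---|---|
| 3 | $1,1,1,1$ | $wz^2+y^3$ | cusp | $(4,3,6)$ | $E_6$ |
| 3 | $1,1,1,1$ | $wz^2+y^2z$ | tacnode | $(3,2,4)$ | $D_5$ |
| 3 | $1,1,1,1$ | $y^3+z^3$ | triple point | $(2,2,3)$ | $D_4$ |
| 2 | $1,1,2,1$ | $z^2+wy^3$ | cusp | $(4,9,6)$ | $E_7$ |
| 2 | $1,1,2,1$ | $z^2+y^4$ | tacnode | $(3,6,4)$ | $E_6$ |
| 1 | $1,2,3,1$ | $z^2+y^3$ | cusp | $(10,15,6)$ | $E_8$ |

Give each monomial a bidegree $(m,u)$. Here $m$ is the weighted degree from the second column, and $u$ gives $x,y,z,w$ the weights $0,\alpha,\beta,\gamma$.

The weight $\ell=\gamma m-u$ satisfies $\ell(x)=\gamma$ and $\ell(w)=0$. The pair $(\ell(y),\ell(z))$ is $(2,3)$ for a cusp, $(1,2)$ for a tacnode, and $(1,1)$ for a triple point. In particular, every monomial satisfies
$$0\le u\le\gamma m.\tag{1}$$

The polynomial
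$$F_0=xw^{e-1}+T(y,z,w)$$
has bidegree $(e,(e-1)\gamma)$. Every other monomial of $F$ has $\ell>\gamma$, that is, $u<(e-1)\gamma$. Every monomial of $f-F$ has $m\le e-1$, and so $u\le(e-1)\gamma$ by (1). Hence, for every $t>0$, the top part of $f$ for the weight $m+tu$ is $F_0$.

The partial derivatives show that the singular locus of $C=\{F_0=0\}\subset\mathbb A^4$ is exactly the $x$-axis. Thus $C$ is normal and irreducible.

### The ray

For $t=p/q\ge0$ in lowest terms, let $a(t)$ be the weight $qm+pu$. Every row of the table satisfies $\alpha+\beta+\gamma-(e-1)\gamma=1$, so
$$k=q+p.$$
The weights have no common factor, because such a factor would divide both $q$ and $k$. So $a(t)$ is admissible. We define
$$v_{P,t}=v_{a(t)}.$$
Then $v_{P,0}=\operatorname{ord}_S$, and $C_{a(t)}=C$ for all $t>0$.

For the lexicographic order with $w>x>y>z$, each of $f$, $F$ and $F_0$ has leading monomial $xw^{e-1}$. So every nonzero $g\in R$ has a unique *reduced* representative, in which no monomial is divisible by $xw^{e-1}$. No nonzero sum of its terms is divisible by $F$ or $F_0$. This one representative therefore computes $\deg_{a(t)}g$ and $\bar g$ for all $t\ge0$:
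$$\deg_{a(t)}g=q\,\varphi_g(t),\qquad\varphi_g(t)=\max\,(m+tu),\tag{2}$$
where the maximum is over its monomials. The function $\varphi_g$ is convex and piecewise linear, with finitely many break points, all rational.

### The tower

Let $\sigma\colon\tilde S\to S$ be the minimal log resolution of $T$ over $P$. It is a tower of three blow-ups for a cusp, two for a tacnode, and one for a triple point. Denote its exceptional curves by $E_1,E_2,\dots$, and the last one by $E$.

In the chart $w=1$, the functions $y,z$ are local coordinates on $S$ at $P$. In these coordinates, $\operatorname{ord}_E$ is the monomial valuation with weights $\ell(y),\ell(z)$. Its log discrepancy over $S$ is $\ell(y)+\ell(z)=\gamma-1$.

The next lemma refines Theorem CPW: the top of this tower always detects the failure of log canonicity.

**Lemma 3.** *If $D\sim_{\mathbb Q}-K_S$ is effective and $(S,D)$ is not lc at $P$, then $\operatorname{ord}_ED>\gamma-1$.*

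*Proof.* For any divisor $D'$ on $S$, define $B_{D'}$ by $K_{\tilde S}+B_{D'}=\sigma^*(K_S+D')$. Suppose that the lemma fails, so that the coefficient of $E$ in $B_D$ is at most $1$.

Over $P$, the divisor $B_T$ has simple normal crossings. Its coefficient is $2$ on $E$ and $1$ on every other component. In particular $D\ne T$.

As in [CPW], subtract the largest possible multiple of $T$ and write $D=\lambda T+(1-\lambda)D_1$. Here $0\le\lambda<1$, and $D_1\sim_{\mathbb Q}-K_S$ is effective and omits a component of $T$. By Theorem CPW, $(S,D_1)$ is lc at $P$. Since $B_D=\lambda B_T+(1-\lambda)B_{D_1}$, the pair $(\tilde S,B_D)$ is lc along $\sigma^{-1}(P)\setminus E$. It therefore fails to be lc at some point $Q\in E$.

Let $B'$ be the positive part of $B_D$ with the component $E$ removed. Then $(\tilde S,E+B')$ is not lc at $Q$, so inversion of adjunction gives
$$(B'\cdot E)_Q>1.\tag{3}$$

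Write $D=\sum b_iT_i+\Delta$, where the $T_i$ are the components of $T$ and $\Delta$ contains none of them. Let $n_1\ge n_2\ge\cdots$ be the multiplicities of the strict transforms of $\Delta$ at the successive centres of $\sigma$. Let $n=\tilde\Delta\cdot E$ be the last of them.

Exactly three other components of $\sigma^{-1}(T)$ meet $E$, transversally and at distinct points. We show that the coefficient in $B_D$ of each one is at most $1-n$. One of these coefficients is some $b_i\ge0$, so this also gives $n\le1$. Together these bounds contradict (3).

*Cusp.* Here $T$ is irreducible, with coefficient $b$, and
$$2n_1+n_2+n_3\le\Delta\cdot T=K_S^2(1-b).$$
So $b\le1$ and $2n_1+n_2+n_3\le3(1-b)$. The three coefficients are $b$, $\;2b+n_1-1$ and $3b+n_1+n_2-2$. The required bounds are
$$n_3\le1-b,\qquad n_1+n_3\le2(1-b),\qquad n_1+n_2+n_3\le3(1-b).$$
All three follow, since $n_1\ge n_2\ge n_3$.

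*Tacnode.* Here $T=T_1+T_2$, with $T_1\cdot T_2=2$ and $T_j^2\in\{-1,0\}$. For $\{i,j\}=\{1,2\}$,
$$0\le n_1+n_2\le\Delta\cdot T_j=2-2b_i+(1-b_j)T_j^2.$$
By degree, one of $b_1,b_2$ is at most $1$. The displayed inequality then shows that the other is too. Hence $n_1+n_2\le2-2b_i$ for $i=1,2$. This gives $b_i\le1-n_2$. Averaging over $i$ gives $b_1+b_2+n_1-1\le1-n_2$, which is the bound for $E_1$.

*Triple point.* Here $T$ consists of three lines. For $\{i,j,l\}=\{1,2,3\}$,
$$2n_1\le\Delta\cdot(T_j+T_l)=2-2b_i,$$
so $b_i\le1-n_1$. ∎

## 5. Log canonicity on the degenerate cone

Fix a special point $P$, a rational number $t=p/q>0$ in lowest terms, and a nonconstant $g\in R$. Put $a=a(t)$. Among the bidegrees occurring in the reduced leading form $\bar g$, let $(m_-,u_-)$ have the least $u$ and let $(m_+,u_+)$ have the greatest $u$. By (2), they give the linear pieces of $\varphi_g$ immediately to the left and to the right of $t$.

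**Proposition 4.**

1. *If $u_-=u_+$ and $u_-\le m_-$, then $(C,D_a(g))$ is lc on $\{x\ne0\}$.*
2. *If $u_-\le m_-$ and $u_+\ge m_+$, then $(C,D_a(g))$ is lc everywhere.*

*Proof.* Put $M=\deg_ag$ and $c=(q+p)/M$. Every bidegree in $\bar g$ satisfies $qm+pu=M$. So the values of $u$ in $\bar g$ are congruent modulo $q$, and $cu-1$ has the same sign as $u-m$. By (1), and since $p\ge1$,
$$cu_+\le\frac{\gamma(q+p)}{q+\gamma p}\le\kappa:=\frac{\gamma(q+1)}{q+\gamma}.\tag{4}$$

**Step 1: passage to $\mathbb A^2$.** The slice $C\cap\{x=1\}$ is the Du Val surface $w^{e-1}+T(y,z,w)=0$, whose type is listed in the table. (In the first two rows, complete the square in $w$.) By Klein's classical description it is $\mathbb A^2/G$, where $G\subset\mathrm{SL}_2(\mathbb C)$ is the corresponding binary polyhedral group. The functions $y,z,w$ are invariant forms of degrees $2\alpha,2\beta,2\gamma$ in the coordinates $\xi=(\xi_1,\xi_2)$.

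Every $G$-orbit in $\mathbb P^1$ has at least $2$ points, and at least $4$ in the types $E_n$. Every nonconstant invariant has degree at least $4$, and at least $6$ in the types $E_n$.

Set $\hat g(\xi)=\bar g(1,y(\xi),z(\xi),w(\xi))$. Each bihomogeneous part of $\bar g$ is nonzero on $C$, hence on the slice. So $\hat g$ is a $G$-invariant polynomial of order $2u_-$ at the origin and of degree $2u_+$. It is also semi-invariant under the group $\mu_{2q}$ of scalar matrices.

Using the $\mathbb G_m$-action with weights $a$, define
$$\pi\colon\mathbb G_m\times\mathbb A^2\to C\cap\{x\neq0\},\qquad(\zeta,\xi)\mapsto\zeta\cdot(1,y(\xi),z(\xi),w(\xi)).$$
This map is finite, surjective and étale in codimension one. The residue form $\theta$ generating $\omega_C$ has weight $k=q+p=cM$. Therefore
$$\pi^*\theta=\mathrm{const}\cdot\zeta^{k}\,\frac{d\zeta}{\zeta}\wedge d\xi_1\wedge d\xi_2,\qquad\pi^*\bar g=\zeta^M\hat g.\tag{5}$$

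**Step 2: proof of (1).** Here $\hat g$ is an invariant binary form of degree $2u$, with $cu\le1$. Since $G$ fixes no point of $\mathbb P^1$, each linear factor has multiplicity at most $u$. After blowing up the origin, the pair $(\mathbb A^2,c\operatorname{div}\hat g)$ has simple normal crossings. The lines have coefficients at most $cu\le1$, and the exceptional curve has coefficient $2cu-1\le1$. So this pair is lc, and (1) follows by means of $\pi$.

**Step 3: reduction of (2) to a ruled surface.** Now $cu_-\le1\le cu_+$. Let $\mathbb F_1$ be the blow-up of $\mathbb P^2\supset\mathbb A^2$ at the origin. On it, put
$$B_1=c\operatorname{div}(\hat g)-\operatorname{div}(d\xi_1\wedge d\xi_2).$$
Then $K_{\mathbb F_1}+B_1\sim_{\mathbb Q}0$. The exceptional curve has coefficient $2cu_--1$ in $B_1$, and the line at infinity has coefficient $3-2cu_+$.

Let $\nu$ be a divisorial valuation centred on $C$, and let $\hat\nu$ be an extension of it to $\mathbb C(\zeta,\xi)$. The powers of $\zeta$ in (5) cancel, and we get
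$$A_\theta(\nu)-c\,\nu(\bar g)=A_{\frac{d\zeta}\zeta\wedge d\xi_1\wedge d\xi_2}(\hat\nu)-c\,\hat\nu(\hat g).$$
The right side is a log discrepancy of the product of the pairs $(\mathbb P^1,0+\infty)$ and $(\mathbb F_1,B_1)$. This product is projective, so the statement also covers valuations centred in $\{x=0\}$. It therefore suffices to prove that $(\mathbb F_1,B_1)$ is lc.

Consider the quotient $\rho\colon\mathbb F_1\to Z=\mathbb F_1/\mu_{2q}\cong\mathbb F_{2q}$. It is ramified, with index $2q$, exactly over the negative section $\Gamma_0$ and the section at infinity $\Gamma_\infty$. Write $K_{\mathbb F_1}+B_1=\rho^*(K_Z+B)$. Then $B$ is $G$-invariant, $K_Z+B\equiv0$, and
$$B=\Delta+b_0\Gamma_0+b_\infty\Gamma_\infty,\qquad b_0=1-\frac{1-cu_-}{q},\qquad b_\infty=1-\frac{cu_+-1}{q},$$
where $\Delta\ge0$ contains neither section.

We have $0\le cu_-\le1$, and $1\le cu_+\le\kappa<q+1$ by (4). So $b_0,b_\infty\in[0,1]$, and $B$ is effective. By the ramification formula, it remains to prove that $(Z,B)$ is lc.

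**Step 4: horizontal components have coefficient at most $1$.** A component of $\Delta$ that dominates the base of $Z\to\mathbb P^1$ comes from a non-homogeneous irreducible factor of $\hat g$. If this factor has multiplicity $j$, the component has coefficient $cj$.

Let $h$ be the product of the distinct translates of this factor under $G$ and $\mu_{2q}$, taken up to scalars. Then $h^j$ divides $\hat g$, so (4) gives
$$cj\le\frac{2\kappa}{\deg h}.$$

The polynomial $h$ is non-homogeneous and semi-invariant under both groups. The degrees of its homogeneous parts are congruent modulo $2q$, so $\deg h\ge2q$. If $h(0)\ne0$, then $h$ is $G$-invariant. If $h(0)=0$, its lowest homogeneous part vanishes on a whole $G$-orbit of lines, and $\deg h$ exceeds the degree of that part by at least $2$. In both cases $\deg h\ge4$, and $\deg h\ge6$ in the types $E_n$.

There are three cases.

* If $q\ge3$, then $\gamma\le q^2$, which gives $\kappa\le q$.
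* If $q\le2$ and $\gamma\le4$, then $\kappa\le3\gamma/(\gamma+2)\le2$.
* If $q\le2$ and $\gamma=6$, then $\kappa\le9/4$ and the type is $E_n$.

In each case $2\kappa\le\deg h$, so $cj\le1$.

**Step 5: connectedness.** Suppose that $(Z,B)$ is not lc. Put $B_0=(1-\frac1{2q})\Gamma_0$. The divisor $-(K_Z+B_0)$ has degree $1$ on $\Gamma_0$ and positive degree on a fibre, so it is ample.

For small rational $\varepsilon>0$, let $B_\varepsilon=(1-\varepsilon)B+\varepsilon B_0$. This divisor is effective and $G$-invariant, $-(K_Z+B_\varepsilon)$ is ample, and $(Z,B_\varepsilon)$ is not lc. So its non-klt locus is nonempty, connected and $G$-invariant.

By Steps 3 and 4, all horizontal coefficients of $B_\varepsilon$ are less than $1$. The non-klt locus thus contains no horizontal curve. Its image in $\mathbb P^1$ is then a single point fixed by $G$, and no such point exists. ∎

## 6. Proofs of the theorems

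### Proof of Theorem C

Let $(X,\Sigma)$ be a Fano completion, let $\nu=\operatorname{ord}_\Sigma$, and let $L$ be as in Lemma 2. Suppose that $\nu$ is neither $\operatorname{ord}_S$ nor any $v_{P,t}$.

Apply Lemma 2 with $a=\mathbf d$. The punctured cone $C_{\mathbf d}\setminus\{0\}$ is a $\mathbb G_m$-bundle over $S$. Let $P\in S$ be the image of the point $o$. For general $g\in L$, of weighted degree $m_0$, the divisor
$$D=\tfrac1{m_0}\operatorname{div}\bar g\sim_{\mathbb Q}-K_S$$
is not lc at $P$. By Theorem CPW, $P$ is special. We use the coordinates of §4 at $P$.

A complex vector space is not a countable union of proper subspaces. So we can choose one $g\in L$ satisfying the conclusion of Lemma 2 for all the weights $a(t)$, $t\in\mathbb Q_{\ge0}$. We examine the linear pieces $m+tu$ of $\varphi_g$ on $[0,\infty)$.

*On the first piece, $u<m$.* This piece is $m_0+tu_0$, where $u_0$ is the greatest value of $u$ in the leading form $\bar g$ for $t=0$. Let $g_0$ be the part of $\bar g$ of bidegree $(m_0,u_0)$. On $S$, in the chart $w=1$,
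$$x=-T(y,z,1)+(\text{terms of higher }\ell\text{-weight}).$$
Since $F_0$ does not divide $g_0$, the polynomial $g_0(-T(y,z,1),y,z,1)$ is nonzero. It is therefore the initial form of $\bar g$ at $P$, and
$$\operatorname{ord}_ED=\gamma-u_0/m_0.$$
Lemma 3 now gives $u_0<m_0$.

*On the last piece, $u>m$.* The function $x$ is regular and nonconstant on $V$, so it has a pole along $\Sigma$. Thus $-\nu(x)>0$. As $t\to\infty$, the ratios of the weights of $y,z,w$ to the weight of $x$ tend to infinity. So for large rational $t$, the maximum $s$ in Lemma 1 is attained only by $x$, and $o$ is a nonzero point of the $x$-axis.

Beyond the last break point, $\bar g$ has a single bidegree $(m,u)$. The pair $(C,D_{a(t)}(g))$ is not lc at $o$, so Proposition 4(1) forces $u>m$.

*Conclusion.* The sign of $u-m$ is negative on the first piece and positive on the last. Hence there is a break point $t_0>0$ at which $u_-\le m_-$ and $u_+\ge m_+$. It is rational. By Proposition 4(2), the pair $(C,D_{a(t_0)}(g))$ is lc. This contradicts the choice of $g$ and proves the first assertion.

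Conversely, let $a=a(t)$ with $t>0$. Let $X=(\mathcal V\setminus\{0\})/\mathbb G_m\subset\mathbb P(1,a)$, with $\mathcal V$ as in the proof of Lemma 1. Its boundary $\Sigma$ has valuation $v_{P,t}$, and $-(K_X+\Sigma)=k\Sigma$ is ample.

Locally, $C\setminus\{0\}$ is either smooth or the product of a Du Val surface and a smooth curve. So $(\mathcal V,C)$ is plt near $C\setminus\{0\}$ by [KM, 5.50]. The charts of $X$ are quotients of slices of $\mathcal V$ by cyclic groups acting freely in codimension one. Hence $(X,\Sigma)$ is plt near $\Sigma$. ∎

### Proof of Theorem A

An isomorphism $V\cong V'$ makes $(Y',S')$ a Fano completion of $V$. The graded ring of $R$ for $\operatorname{ord}_{S'}$ is the coordinate ring of $\{F'=0\}$, which has an isolated singularity. The graded ring for $v_{P,t}$ with $t>0$ is $\mathcal O(C)$, and $C$ is singular along a line. So Theorem C gives $\operatorname{ord}_{S'}=\operatorname{ord}_S$.

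The isomorphism therefore preserves the filtrations by weighted degree. Since $Y=\operatorname{Proj}\bigoplus_{n\ge0}R_{\le n}$, and similarly for $Y'$, it extends to an isomorphism $Y\to Y'$. For cubics, $R_{\le1}$ has basis $1,x_1,\dots,x_4$, so the isomorphism is affine-linear. ∎

### Proof of Theorem B

Put $U=\mathbb P(\mathbf d)\setminus S$ and $V=\{F=1\}$, so that $U=V/\mu_e$. As the Milnor fibre of an isolated singularity in four variables, $V$ is smooth and simply connected [Mi]. The group $\mu_e$ acts freely outside a finite set, whose image is the singular locus of $U$. (This set is empty for cubics.) Its complement $V^\circ$ is thus the universal cover of the smooth locus of $U$.

An isomorphism $U\to U'$ lifts to an isomorphism $V^\circ\to V'^\circ$ of these finite étale covers. The lift extends to an isomorphism $V\to V'$, because both varieties are normal and affine. By Theorem A, it matches the boundary valuations of $Y$ and $Y'$.

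These valuations restrict to $e\operatorname{ord}_S$ on $\mathbb C(U)$ and to $e\operatorname{ord}_{S'}$ on $\mathbb C(U')$. So the given isomorphism identifies $H^0(\mathbb P(\mathbf d),nS)$ with $H^0(\mathbb P(\mathbf d),nS')$ for all $n$. Taking $\operatorname{Proj}$ extends it to an automorphism of $\mathbb P(\mathbf d)$.

Finally, let $S$ be a smooth cubic surface. By [BPvS, Theorem C(2) and §2], the image of any open embedding $\mathbb P^3\setminus S\hookrightarrow\mathbb P^3$ is the complement of a smooth cubic surface. The last assertion follows from the first. ∎

**Remark.** Every smooth cubic surface has special points, namely the points of its Hessian curve. If $Y$ is a smooth cubic threefold, then $\operatorname{Cl}(V)=0$, so the completions attached to the $v_{P,t}$ are $\mathbb Q$-factorial of Picard rank one. Thus $V$ is not super-rigid in the sense of [CDP], and Theorem A cannot be obtained from their super-rigidity criteria.
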